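\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathbb T}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{thmPlanar}{Theorem \ref{thm:planar}}
\newtheorem*{thmLift}{Theorem \ref{thm:lift}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Legendrian Links and Heegaard Floer Homology in Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\widehat{HF}(Y;\Z)$ is torsion-free for every rational homology sphere $Y$ of Heegaard genus at most two, and that $\widehat{HFK}(K;\Z)$ is torsion-free for every knot $K$ of bridge number at most three or tunnel number one. The proof uses Legendrian knot theory, through an extension of Leverson's theorem on lifting augmentations to representations of all ranks.
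\end{abstract}
\maketitle

\section{Introduction}

The Chekanov--Eliashberg differential graded algebra (DGA) of a Legendrian link in standard contact $\R^3$ was defined over $\Z/2$ in \cite{Ch} and over $\Z[t,t^{-1}]$ in \cite{ENS}. Its simplest representations, the augmentations, depend very little on the coefficients. Extending work of Fuchs, Ishkhanov, and Sabloff \cite{Fu,FI,Sab}, Leverson \cite{Le} proved that a knot has an augmentation to a given field exactly when its front has a normal ruling. She also proved that evenly graded augmentations send $t$ to $-1$, and that augmentations to $\Z/2$ lift to $\Z$.

Dependence on coefficients is also a long-standing question for Heegaard Floer homology \cite{OS1} and knot Floer homology \cite{OS2,Ra}, where it amounts to asking whether the integral groups have torsion. Jabuka and Mark \cite{JM} found torsion for products of a surface and a circle. For small knots, computations found none \cite{Dr}. A recent preprint \cite{Tor} shows that $\Z/n$ summands do occur, both for knots and for integral homology spheres. It remains to understand which manifolds and knots can have torsion. In a Heegaard diagram with one $\alpha$ curve and one $\beta$ curve, the hat complex counts bigons on a surface and is understood. With two curves of each kind, it counts holomorphic disks in a four-manifold.

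The main result of this paper settles the case of two curves, by presenting that four-manifold with a Legendrian link. Recall that a {\bf $(g,b)$-knot} is a knot in $b$-bridge position, $b\geq1$, with respect to a Heegaard surface of genus $g$. In \S\ref{sec:heegaard} we will show:

\begin{thm}\label{thm:main}
Let $Y$ be a rational homology $3$-sphere.
\begin{enumerate}
\item If $Y$ has Heegaard genus at most two, then $\widehat{HF}(Y;\Z)$ is a free abelian group.
\item If $K\subset Y$ is a $(g,b)$-knot with $g+b\leq3$, then $\widehat{HFK}(Y,K;\Z)$ is a free abelian group.
\end{enumerate}
\end{thm}

Part (2) covers all knots in $S^3$ of bridge number at most three. It also covers all knots of tunnel number one, since these are $(2,1)$-knots. In all of these cases a calculation over $\Z/2$ determines the answer over $\Z$ and over every field. In particular, a manifold of genus two which is an L-space over one field is an L-space over all of them. Read in the other direction, the theorem says that torsion in $\widehat{HF}$ of a rational homology sphere forces Heegaard genus at least three, and that torsion in $\widehat{HFK}$ forces bridge number at least four. We do not treat the other versions of Heegaard Floer homology, and we do not know whether torsion occurs in genus three.

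Theorem \ref{thm:main} is deduced from a statement about Lagrangian surfaces, which we prove in \S\ref{sec:floer}.

\begin{thm}\label{thm:planar}
Let $L_0,L_1$ be connected oriented exact Lagrangian surfaces of genus zero in a four-dimensional Weinstein domain, with nonempty and disjoint Legendrian boundaries. Give each the spin structure which bounds on every boundary circle. Then $HF(L_0,L_1;\Z)$ is a free abelian group.
\end{thm}

This in turn rests on a lifting theorem. Let $\B(\Lambda)$ be the $\Z/2$-graded DGA of a Legendrian link $\Lambda$, with $t=-1$ on every component. Precise definitions are in \S\ref{sec:background}. Throughout, $p$ is a prime, $\kk=\overline{\mathbb F}_p$, and $\OO$ is the ring of integers of $\overline\Q_p$. Thus $\OO$ is a local domain of characteristic zero with residue field $\kk$.

\begin{thm}\label{thm:lift}
Let $\Lambda$ be an oriented Legendrian link in $\R^3$. Every finite-dimensional $\Z/2$-graded representation of $\B(\Lambda)$ over $\kk$ is the reduction of a representation over $\OO$.
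\end{thm}

For example, the left handed trefoil in \cite{Le} has six generators, all odd, and the nonzero differentials are
\[\partial c_4=t+c_1c_2,\qquad\partial c_5=1+c_2c_3,\qquad\partial c_6=1+c_3c_1.\]
It has no $\Z/2$-graded augmentation. In a representation on $V^0\oplus V^1$ with $t=-1$, the equations become $c_1=c_2=-c_3$ and $c_3^2=1$. A solution is thus an isomorphism $V^0\to V^1$, and this lifts. The value of $t$ matters: the unknot has $\partial q=t+1$, so with $t=1$ it has a representation in characteristic two and none in characteristic zero.

Several ideas in the proof come from earlier work. Henry and Rutherford \cite{HR} used Barannikov normal forms to divide the augmentations into pieces indexed by rulings. Each piece is a product of a torus and an affine space, which explains why augmentations lift. In higher rank $t=-1$ is a matrix equation, and the corresponding pieces are no longer of this form. We therefore subdivide repeatedly, according to relative positions of subspaces in a local system on a surface, in the spirit of Fock--Goncharov \cite{FG} and Mellit \cite{Me}. A precedent for Theorem \ref{thm:planar} is the calculation by Khovanov and Seidel \cite{KS} of Floer homology in $A_n$ Milnor fibers from intersection numbers of arcs. The passage from tori to annuli in \S\ref{sec:heegaard} uses the winding construction of Ozsv\'ath and Szab\'o \cite{OS2}.

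\subsection{Outline of the article}
\S\ref{sec:background} describes the DGA in terms of matrices and states the results from Floer theory that we use. \S\ref{sec:systems} proves a lifting theorem for a class of matrix equations. \S\ref{sec:lift} converts a representation into a solution of such equations and back, which proves Theorem \ref{thm:lift}. Theorem \ref{thm:planar} is proved in \S\ref{sec:floer}, and Theorem \ref{thm:main} in \S\ref{sec:heegaard}.

\section{Background Material}\label{sec:background}

\subsection{The DGA and its representations}\label{sec:dga}
Let $\Lambda$ be an oriented Legendrian link with a front in plat position. Write $c_1,\dots,c_n$ for its crossings, from left to right, and $q_1,\dots,q_m$ for its right cusps. Number the cusps and the $2m$ strands from top to bottom. {\bf Slice $r$} is a vertical line between $c_r$ and $c_{r+1}$, with slices $0$ and $n$ next to the cusps. Strand $i$ of slice $r$ lies on a component $K_r(i)$. Set $\mu_r(i)=0$ if it is oriented to the right and $\mu_r(i)=1$ otherwise. If $c_r$ is the crossing of strands $i_r$ and $i_r+1$, the degrees in $\Z/2$ are
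\[|c_r|=\mu_r(i_r)+\mu_r(i_r+1),\qquad|q_j|=1.\]
Choose a sign $t_j=\pm1$ at each right cusp, so that the product of these signs on each component is $-1$.

The algebra $\B=\B(\Lambda)$ has one idempotent $e_K$ for each component $K$, and has a $\Z$-basis consisting of these and the composable words in the $c_r$ and $q_j$. Its differential is
\[\partial c_r=a^{r-1}_{i_r,i_r+1},\qquad\partial q_j=t_j+a^n_{2j-1,2j},\]
where a scalar stands for a multiple of the appropriate idempotent. The elements $a^r_{ij}$, for $i<j$, count disks to the left of slice $r$. They are given by the following recursion, which is the form taken in \cite{NRSSZ} by the signs of \cite{ENS}. We have $a^0_{2j-1,2j}=1$, and all other $a^0_{ij}$ vanish. Put $i=i_r$, $c=c_r$, and $a=a^{r-1}$. Then $a^r_{i,i+1}=0$, and for $h<i$ and $l>i+1$,
\begin{equation}\label{eq:recursion}
\begin{aligned}
a^r_{h,i}&=a_{h,i+1}+a_{h,i}c,&\qquad a^r_{h,i+1}&=a_{h,i},\\
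a^r_{i+1,l}&=a_{i,l}-(-1)^{|c|}c\,a_{i+1,l},&a^r_{i,l}&=a_{i+1,l}.
\end{aligned}
\end{equation}
The remaining entries are unchanged.

\begin{defn}
A {\bf representation} of $\B$ over a commutative ring $R$ consists of free $\Z/2$-graded $R$-modules $V_K$ of finite rank and a graded algebra map $\rho:\B\to\operatorname{End}(\bigoplus V_K)$, such that $\rho(e_K)$ is the projection to $V_K$ and $\rho\circ\partial=0$.
\end{defn}

Let $\epsilon$ be the operator which is $(-1)^e$ on the part $V_K^e$ of degree $e$. Let
\[C_r=\bigoplus_{i=1}^{2m}V_{K_r(i)},\]
with the grading of the $i$th summand shifted by $\mu_r(i)$. We write endomorphisms of $C_r$ in blocks according to this sum. Let $s_r:C_r\to C_{r-1}$ exchange summands $i_r$ and $i_r+1$. Given maps $\rho(c_r)$ of the correct degrees, let $u_r$ be the even automorphism of $C_{r-1}$ which differs from the identity by the block $\rho(c_r)$ in position $(i_r,i_r+1)$. Let $d_0$ be the odd endomorphism of $C_0$ with blocks $\epsilon$ in the positions $(2j-1,2j)$ and zero elsewhere, and put
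\[d_r=(u_rs_r)^{-1}d_{r-1}(u_rs_r).\]

\begin{lem}\label{lem:matrix}
The maps $\rho(c_r)$, together with arbitrary odd maps $\rho(q_j)$, define a representation if and only if every $d_r$ is strictly block upper triangular and the $(2j-1,2j)$ block of $d_n$ is $-t_j\epsilon$ for every $j$.
\end{lem}

\begin{proof}
Suppose that $d_{r-1}$ is the strictly upper triangular matrix with blocks $\epsilon\rho(a^{r-1}_{ij})$. Multiplying out and comparing with \eqref{eq:recursion}, we see that the blocks of $d_r$ above the diagonal are $\epsilon\rho(a^r_{ij})$. The only other block which can be nonzero is $\epsilon\rho(\partial c_r)$, in position $(i_r+1,i_r)$. The lemma follows by induction on $r$.
\end{proof}

\subsection{Rulings}
An endomorphism $D$ of a module with a basis is a {\bf matching} if the basis is partitioned into pairs $(v,w)$ with $Dv=w$ and $Dw=0$.

\begin{lem}[Barannikov \cite{Ba}]\label{lem:barannikov}
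Let $d$ be an odd endomorphism of a finite-dimensional $\Z/2$-graded vector space, with $\ker d=\operatorname{im}d$. If $d$ is strictly upper triangular in an ordered homogeneous basis, then $b^{-1}db$ is a matching for some even invertible upper triangular $b$.
\end{lem}

When $\rho$ is an augmentation, the matchings obtained from $d_0,\dots,d_n$ pair the strands as in a normal ruling. We will use them in the same way in higher rank.

\subsection{Legendrian surgery}\label{sec:surgery}
All of our Lagrangians are oriented and spin, and their Floer homology is $\Z/2$-graded. Weinstein domains are considered up to Liouville homotopy, which does not change their completions \cite{CE}.

Let $X_\Lambda$ be obtained from the four-ball by attaching Weinstein handles along $\Lambda$, and let $\Delta_K$ be the cocore of the handle attached along $K$. The cocores generate the wrapped Fukaya category \cite{CDGG,GPS}, and their wrapped Floer algebra is quasi-isomorphic to $\B(\Lambda)$ \cite{BEE,Ek,EL}. The value $t=-1$ corresponds to the spin structure which extends over the core \cite[\S3]{EN}. The Yoneda lemma then gives the following.

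\begin{thm}[\cite{BEE,Ek,EL,CDGG,GPS}]\label{thm:surgery}
Let $L\subset X_\Lambda$ be a closed exact Lagrangian. The finite free complex $M=\bigoplus_KCF(\Delta_K,L;\Z)$ is an $A_\infty$-module over $\B$, and
\[\Ext_{\B\otimes\kk}(M\otimes\kk,M\otimes\kk)\cong H^*(L;\kk).\]
\end{thm}

We use left modules. With the opposite convention, one replaces $M$ by its dual, which does not affect whether its homology is free.

\begin{thm}[Seidel {\cite[\S17]{Se}}]\label{thm:twist}
Let $L_0$ be a Lagrangian sphere and $L_1$ a closed exact Lagrangian in a Liouville domain. In the derived Fukaya category over a field, the Dehn twist $\tau_{L_0}L_1$ is isomorphic to the cone of the evaluation map $HF(L_0,L_1)\otimes L_0\to L_1$.
\end{thm}

\begin{rmk}
Several of these references assume $c_1=0$ in order to have a $\Z$-grading, and some work over a field. We use the same constructions with the grading by orientations. The surgery map is defined by signed counts over $\Z$ and is triangular with diagonal entries $\pm1$ \cite[Theorem 1.3]{Ek}, so it is a quasi-isomorphism over $\Z$.
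\end{rmk}

The algebra $\B$ is semifree over its idempotents on finitely many generators. We need two standard consequences. First, an $A_\infty$-module structure can be replaced, up to quasi-isomorphism, by a strict differential graded module structure on any homotopy equivalent complex. In particular, a finite-dimensional module over $\B\otimes\kk$ is quasi-isomorphic to a representation on its homology. Second, if two modules $M,M'$ are free of finite rank over a ring $R$, then $\Ext(M,M')$ is computed by a complex of free $R$-modules of finite rank, whose formation commutes with change of rings. This complex has one summand $\operatorname{Hom}_R(e_KM,e_KM')$ for each idempotent and one similar summand for each generator. The components of a cocycle in the first summands form a chain map $M\to M'$.

\subsection{Heegaard Floer homology}\label{sec:hf}
Let $\Sigma$ be a closed connected oriented surface with a nonempty finite set of base points removed. Let $\alpha_1,\alpha_2$ be disjoint simple closed curves in $\Sigma$, and let $\beta_1,\beta_2$ be another such pair, transverse to the first. The tori $\T_\alpha=\alpha_1\times\alpha_2$ and $\T_\beta=\beta_1\times\beta_2$ lie in $\Sym^2\Sigma$. The complex $CF(\T_\alpha,\T_\beta)$ is generated over $\Z$ by their intersection points, and its differential counts holomorphic strips in $\Sym^2\Sigma$. See \cite{Pe} for its interpretation as a Lagrangian Floer complex and \cite{AM} for the signs.

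For a genus two diagram of $Y$ with one base point, the homology is $\widehat{HF}(Y;\Z)$. A $(g,b)$-knot with $g+b=3$ has a diagram of this kind with genus $g$ and $2b$ base points. The homology is then a direct sum of $2^{b-1}$ copies of $\widehat{HFK}(Y,K;\Z)$ \cite{Ju,Sar}.

\section{Lifting Solutions of Matrix Equations}\label{sec:systems}

In this section we define a class of matrix equations and show that their solutions lift from $\kk$ to $\OO$. The largest equations will describe a local system on a surface. If the surface has boundary, we will replace them by smaller equations in the same class.

\subsection{Definition of a system}

\begin{defn}
A {\bf system} consists of finitely many {\bf relations}
\[\sigma_1P_1\sigma_2P_2\cdots\sigma_lP_l=-1,\qquad l\geq1,\]
together with a pairing. The matrices in a relation are square of a common {\bf size}, which may vary with the relation. The {\bf corners} $\sigma_j$ are fixed signed permutation matrices. The {\bf letters} $P_j$ are distinct unknowns, each an invertible block upper triangular matrix with prescribed block sizes. The pairing partitions the set of all diagonal blocks of all letters into pairs $\{g,g'\}$ of equal size, and imposes
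\[gg'=-1\]
on each pair. A letter is {\bf full} if it has only one diagonal block.
\end{defn}

A system determines a permutation of the set of all rows of all letters, as follows. Start with row $a$ of $P_j$. If $\sigma_je_a=\pm e_b$, pass to column $b$ of $P_{j-1}$, with indices modulo $l$. If this is the $i$th column of the diagonal block $g$, pass to the $i$th row of its partner $g'$.

The orbits of this permutation are the {\bf cycles} of the system. The {\bf sign} of a cycle is the product of the signs $\pm$ met along it. Its {\bf itinerary} is the cyclic word listing the diagonal blocks whose rows it visits.

\begin{defn}
A system is {\bf admissible} if every cycle has sign $-1$ and no itinerary is a proper power.
\end{defn}

\begin{thm}\label{thm:systems}
Every solution over $\kk$ of an admissible system lifts to a solution over $\OO$.
\end{thm}

The proof occupies the rest of this section. It is an induction, first on the largest size $N$ of a relation and then on the number of relations of size $N$. There is nothing to prove for the empty system. We will often use the fact that $GL_N(\OO)\to GL_N(\kk)$ is onto.

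\subsection{The surface of a system}
For each relation of size $N$, take an oriented polygon with its sides labeled by the letters and its corners by the $\sigma_j$. Each side has a row end and a column end. By maximality of $N$, the partner of a full letter of size $N$ is another full letter of size $N$. Glue each such pair of sides, matching the row end of each with the column end of the other. The result is a compact oriented surface, whose boundary sides are the letters which are not full. Let $S$ be one of its components.

Consider an interior vertex of $S$. A cycle through one of its corners stays at that vertex and goes around it. It goes around only once, since its itinerary is not a proper power, and its sign is $-1$. Therefore the product of the corners around an interior vertex is the scalar $-1$. In particular, we may change basis at an interior vertex: this alters the full letters ending there, leaves the corners as they are, and takes solutions to solutions.

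At a boundary vertex $v$, let $\sigma_v$ be the product of the corners. Along a boundary circle we then read a word $\cdots P\sigma_vP'\cdots$.

\begin{lem}\label{lem:local}
Consider the relations of $S$ and the equations pairing its full letters. Up to changes of basis at the interior vertices, their solutions over a commutative ring $R$ correspond, naturally in $R$, to isomorphism classes of the following data:
\begin{enumerate}
\item a local system of free $R$-modules of rank $N$ on the complement of one interior point of $S$, with holonomy $(-1)^{\chi(S)}$ around that point;
\item a basis at each boundary vertex, such that transport along each boundary side has the form $\sigma_vP$, with $P$ of the block shape prescribed for that side.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the letters and corners as parallel transport maps. The holonomy is $-1$ around each polygon, around each interior vertex, and around the loop formed by the two sides of each interior edge. So a solution defines a local system on the complement of one point in each interior cell, with holonomy $-1$ around each of these points. Conversely, such a local system and a basis at every vertex define a solution, provided that the boundary letters have the right shape.

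The boundary has equally many vertices and edges, so the number of interior cells has the parity of $\chi(S)$. Tensoring with a fixed rank one local system with holonomies $\pm1$, trivialized along $\partial S$, removes all the punctures but one and leaves holonomy $(-1)^{\chi(S)}$ there.
\end{proof}

\subsection{Closed surfaces}
Suppose that $S$ is closed. Its letters are paired only with one another, so the system is the disjoint union of the relations of $S$ and an admissible system to which the induction applies. Since $\chi(S)$ is even, Lemma \ref{lem:local} reduces this case to the following.

\begin{lem}
If $S$ is a closed oriented surface, every homomorphism $\pi_1S\to GL_N(\kk)$ lifts to $GL_N(\OO)$.
\end{lem}

\begin{proof}
Let $Z$ be the scheme of homomorphisms over $\Z_p$. A $\kk$-point lifts exactly when it lies in the closure of the generic fiber of $Z$. Hence the points which lift form a Zariski closed subset of $Z(\kk)$.

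The sphere is trivial. For the torus, pairs of simultaneously diagonalizable matrices lift, and they are dense among commuting pairs \cite{MT}. In genus $h\geq2$, the scheme $Z$ is a fiber of the product of commutators $GL_N^{2h}\to SL_N$, so it is locally cut out by $N^2-1$ equations in a smooth scheme. By Liebeck and Shalev \cite{LS}, its special fiber has dimension $(2h-1)N^2+1$. This is the expected dimension, so $Z$ is flat over $\Z_p$ and every point lifts.
\end{proof}

\subsection{Surfaces with boundary}
Suppose that $\partial S\neq\emptyset$, and fix a solution over $\kk$.

\medskip\noindent{\bf Step 1: A new decomposition of $S$.}
Choose a spine of $S$ in its interior, with vertices of valence at most three. If $S$ is a disk, take an interval. Join each boundary vertex to the spine by an arc, with the arcs disjoint and ending in the interiors of edges. The resulting graph $\Gamma$ has interior vertices of valence at most three. It cuts $S$ into polygons, each with exactly one side on $\partial S$.

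Replace the relations of $S$ by one relation for each new polygon. Keep the letters on $\partial S$, and put a pair of full letters on each edge of $\Gamma$. Label the two corners at a boundary vertex $v$ by $\sigma_v$ and $1$. At an interior vertex, label one corner by $-1$ and the others by $1$. The data in Lemma \ref{lem:local} are the same for the old and new relations, and changes of basis lift. So it suffices to lift the corresponding solution of the new system.

We check that the new system is admissible. This is clear for the cycles at interior vertices of $\Gamma$. Call all other cycles {\bf outer}. They correspond, with the same signs, to the old cycles which do not belong to an interior vertex of $S$. Delete the full letters of $S$ from the itinerary of such a cycle. This leaves a nonempty cyclic word $\omega$, the same for both systems. In either system the itinerary is recovered from $\omega$ by inserting, after each block of a boundary letter, the fixed sequence of full letters around the vertex at the row end of that letter. Thus the itinerary is a proper power if and only if $\omega$ is. Admissibility of the old system shows that it is not.

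\medskip\noindent{\bf Step 2: Adapted bases.}
Each polygon now has exactly one letter $P$ which is not full. Let $A\subset\kk^N$ be the coordinate subspace belonging to its first block. Then $P$ preserves $A$, and $0<\dim A<N$. The holonomy around the polygon is a scalar, so parallel transport gives a well-defined subspace, still called $A$, at both ends of each of its sides.

At a boundary vertex, the two polygons give two coordinate subspaces. At an interior vertex the corners are scalars, and we have at most three subspaces of $\kk^N$, one for each corner. We use the classification of triples of subspaces, which is the case $D_4$ of Gabriel's theorem \cite{Ga}. It says that such a configuration is a direct sum of configurations of two kinds:
\begin{itemize}
\item a line, in which each subspace is zero or the whole line;
\item a plane, in which the three subspaces are distinct lines.
\end{itemize}
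The second kind occurs only at trivalent vertices. After changing basis at each interior vertex, we may assume that the configuration is the reduction of one over $\Z$. In it, each line has a chosen generator, and the three lines in each plane are spanned by vectors $v_1,v_2,v_3$ with $v_1+v_2+v_3=0$, any two of which form a basis of the plane.

Now take an end of an edge of $\Gamma$, and let $A,A'$ be the subspaces coming from its two sides. At an interior vertex, take the basis of $\Z^N$ consisting of the chosen generators of the lines and, in each plane, the two vectors $v_i$ belonging to $A$ and $A'$. At a boundary vertex, take the standard basis. Order the basis in four groups: the vectors in both $A$ and $A'$, those in $A$ only, those in $A'$ only, and the rest.

Let $g$ and $g'=-g^{-1}$ be the letters on this edge, in the polygons of $A$ and $A'$ respectively. They carry the pair of subspaces at one end to the pair at the other. So the four groups have the same sizes at both ends, and in our bases
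\begin{equation}\label{eq:shape}
g=\begin{pmatrix}g_{11}&g_{12}&g_{13}&g_{14}\\0&g_{22}&0&g_{24}\\0&0&g_{33}&g_{34}\\0&0&0&g_{44}\end{pmatrix},
\end{equation}
with $g'$ of the same shape. Call a solution over any ring {\bf adapted} if all the letters on $\Gamma$ have this shape in these integral bases. Our solution over $\kk$ is adapted, and we will find an adapted lift.

\medskip\noindent{\bf Step 3: Splitting the relations.}
If the letters on $\Gamma$ have the shape \eqref{eq:shape}, then every factor in the relation of a polygon respects $A$. The relation is therefore equivalent to three equations: its restriction to $A$, the induced relation on the quotient by $A$, and an equation for the off-diagonal block. The last equation determines the entries of $P$ to the right of its first block. These entries occur nowhere else, so we may discard them together with that equation.

In the two remaining relations, $P$ contributes its first block to one and its remaining block triangular part to the other. The letters $g$ and $g'$ contribute
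\[\begin{pmatrix}g_{11}&g_{12}\\0&g_{22}\end{pmatrix},\qquad
\begin{pmatrix}g_{33}&g_{34}\\0&g_{44}\end{pmatrix},\qquad
\begin{pmatrix}g'_{11}&g'_{13}\\0&g'_{33}\end{pmatrix},\qquad
\begin{pmatrix}g'_{22}&g'_{24}\\0&g'_{44}\end{pmatrix}.\]
Here $g_{ii}g'_{ii}=-1$, while
\[g'_{13}=g_{11}^{-1}g_{13}g_{33}^{-1},\qquad g'_{24}=g_{22}^{-1}g_{24}g_{44}^{-1}.\]
So the four off-diagonal blocks may be chosen independently, and $g_{14}$ does not appear at all. The corners induce signed permutation matrices on the subspaces and the quotients. Indeed, the two bases on either side of a corner differ only in their order, in signs, and in the planes, where $v_j\equiv-v_l$ modulo $v_i$ for $\{i,j,l\}=\{1,2,3\}$.

After deleting blocks of size zero, we have a system in which each relation of $S$ has been replaced by two relations of smaller size. Over any ring, an adapted solution is the same as a solution of this smaller system together with arbitrary values of the blocks $g_{14}$.

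\medskip\noindent{\bf Step 4: Admissibility.}
The outer cycles persist with the same signs. Deleting the new blocks $g_{ii}$ and $g'_{ii}$ from the itinerary of one of them gives the word $\omega$ of Step 1. Since $\omega$ is not a proper power, neither is the itinerary.

At an interior vertex there is one cycle for each summand in Step 2. The cycle of a line passes each corner once. Its sign is the product of the scalar corners, which is $-1$. The cycle of a plane goes around the vertex twice, passing alternately through a subspace and a quotient:
\[v_1\mapsto v_1\mapsto-v_3\mapsto-v_3\mapsto v_2\mapsto v_2\mapsto-v_1.\]
The scalar corners contribute a further $(-1)^2$, so the sign is again $-1$. Neither kind of cycle visits the rows of any block twice.

Thus the smaller system is admissible. By induction its solution lifts, and we lift the blocks $g_{14}$ arbitrarily. This completes the proof of Theorem \ref{thm:systems}.\qed

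\section{Lifting Representations}\label{sec:lift}

We now prove the following theorem from the introduction.

\begin{thmLift}
Let $\Lambda$ be an oriented Legendrian link in $\R^3$. Every finite-dimensional $\Z/2$-graded representation of $\B(\Lambda)$ over $\kk$ is the reduction of a representation over $\OO$.
\end{thmLift}

Fix a nonzero representation $\rho$ over $\kk$ and homogeneous bases of the $V_K$, and use the notation of \S\ref{sec:dga}. The maps $\rho(q_j)$ may be lifted arbitrarily, so we may assume $n\geq1$.

\subsection{Representation to system}
For each $r$ we choose an even invertible block upper triangular $b_r$ such that $D_r=b_r^{-1}d_rb_r$ is a matching. For $0<r<n$ this is possible by Lemma \ref{lem:barannikov}, since $d_r$ is conjugate to $d_0$. Take $b_0=\diag(\epsilon,1,\dots,\epsilon,1)$. Let $b_n$ be the identity on the even-numbered summands, and let it send a vector in summand $2j-1$ to the image under $d_n$ of the same vector in summand $2j$. By Lemma \ref{lem:matrix}, the diagonal blocks of $b_n$ in positions $2j-1$ and $2j$ are $-t_j\epsilon$ and $1$.

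With these choices, $D_0$ and $D_n$ have identity blocks in the positions $(2j-1,2j)$ and no other nonzero blocks. Every $D_r$ is strictly block upper triangular, and we regard it as a matrix over $\Z$.

Consider the following equations for even invertible block upper triangular matrices $P_r$ on $C_{r-1}$ and $Q_r$ on $C_r$, where $1\leq r\leq n$.
\begin{enumerate}
\item[(E1)] The matrix $H_r=P_rs_rQ_r$ satisfies $D_{r-1}H_r=H_rD_r$.
\item[(E2)] For $0<r<n$, corresponding diagonal blocks of $Q_r$ and $P_{r+1}$ are inverse to each other.
\item[(E3)] The diagonal blocks in positions $2j-1$ and $2j$ have the form $\epsilon x_j,\ x_j$ in $P_1$, and the form $-t_j\epsilon y_j,\ y_j$ in $Q_n$.
\end{enumerate}
Our representation gives the solution $P_r=b_{r-1}^{-1}u_r$, $Q_r=b_r$ over $\kk$, with $x_j=y_j=1$.

\begin{lem}\label{lem:admissible}
After changes of sign in the unknowns, the equations {\rm(E1)--(E3)} form an admissible system.
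\end{lem}

\begin{proof}
Superscripts $0$ and $1$ will denote restrictions to the even and odd parts of the $C_r$. Treat $H_r$ as a further unknown. To write it as a matrix, reorder the bases so that the targets of the matchings come before the sources, with sources and targets in corresponding orders. The numbers of targets in each degree do not depend on $r$, because the $D_r$ are conjugate by even maps. The equation $D_{r-1}H_r=H_rD_r$ then says that $H_r^0$ and $H_r^1$ are upper triangular with two diagonal blocks, and that the first block of each equals the second block of the other.

For each $r$ we have two relations,
\begin{equation}\label{eq:relations}
(H_r^0)^{-1}\,P_r^0\,s_r^0\,Q_r^0=1,\qquad H_r^1\,(Q_r^1)^{-1}\,(s_r^1)^{-1}\,(P_r^1)^{-1}=1.
\end{equation}
The letters are the displayed factors involving $H$, $P$, and $Q$. The corners are $s_r^0$, $(s_r^1)^{-1}$, and the permutation matrices which reorder the bases. Blocks of size zero are omitted. The diagonal blocks fall into pairs of three types:
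\begin{itemize}
\item a block of $(H_r^0)^{-1}$ and a block of $H_r^1$, with product $1$;
\item the pairs given by (E2), with product $1$;
\item the pairs given by (E3), one for each cusp on $K$ and each $V_K^e$.
\end{itemize}
The two strands at a cusp have opposite orientations, so a pair of the last type has one block in an even relation and one, inverted, in an odd relation. Its product is $(-1)^e$ at a left cusp and $-t_j(-1)^e$ at a right cusp.

There are two types of cycles. Each basis vector of $V_K$ gives a {\bf long} cycle, which runs once around $K$ through rows of the letters $Q_r^0$ and $(P_r^1)^{-1}$. Each pair of the matching $D_r$ gives a {\bf short} cycle in slice $r$, which visits one row of each of
\[P_{r+1}^0,\qquad H_{r+1}^1,\qquad(Q_r^1)^{-1},\qquad(H_r^0)^{-1}.\]
For $r=0$ only the first two of these occur, and for $r=n$ only the last two. No itinerary repeats a block, and at present every cycle has sign $+1$.

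It remains to make the sign of every relation, pair, and cycle equal to $-1$. We use two substitutions.
\begin{enumerate}
\item[(a)] Negate a letter. This changes the sign of its relation and of the pair of each of its blocks.
\item[(b)] Negate the rows belonging to one diagonal block of a letter, and compensate in the preceding corner. This changes the sign of the pair of that block and of each cycle through those rows.
\end{enumerate}
Apply (a) to every $P_r^0$ and $(P_r^1)^{-1}$. All relations and all pairs from (E2) now have sign $-1$, and the pairs at left cusps have changed twice. Apply (b) to each block of every $(H_r^0)^{-1}$. The pairs of the first type and the short cycles in slices $1,\dots,n$ now have sign $-1$. Apply (b) to each block of $P_1^0$. The short cycles in slice $0$ now have sign $-1$, and the pairs at left cusps have sign $-(-1)^e$.

Finally, whenever a pair at a cusp has sign $+1$, apply (b) to its block in $(P_1^1)^{-1}$ or in $Q_n^0$. The only cycles affected are long. The long cycle of a vector in $V_K^e$ acquires a factor $(-1)^e$ at each left cusp of $K$ and a factor $t_j(-1)^e$ at each right cusp. Since $K$ has equally many left and right cusps, the resulting sign is the product of the $t_j$ on $K$, which is $-1$.
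\end{proof}

\subsection{System to representation}
By Lemma \ref{lem:admissible} and Theorem \ref{thm:systems}, our solution lifts to a solution of (E1)--(E3) over $\OO$, which we again call $P_r,Q_r$. The matrix $z=\diag(x_1,x_1,\dots,x_m,x_m)$ commutes with $D_0$. Put
\[U_1=b_0z^{-1}P_1,\qquad U_r=Q_{r-1}P_r\quad(2\leq r\leq n),\qquad M_r=U_1s_1\cdots U_rs_r.\]
By (E2) and (E3), each $U_r$ is block upper triangular with identity diagonal blocks. We call such a matrix unipotent. The reduction of $U_r$ is $u_r$. We have $U_1^{-1}d_0U_1=P_1^{-1}D_0P_1$, and so (E1) and induction give
\begin{equation}\label{eq:conjugate}
M_r^{-1}d_0M_r=Q_rD_rQ_r^{-1}.
\end{equation}

We now move the unwanted entries of the $U_r$ to the right. Let $W_0=1$. Given a unipotent $W_{r-1}$, define $\tilde\rho(c_r)$ to be the $(i_r,i_r+1)$ block of $W_{r-1}U_r$, and let $\tilde u_r$ be the corresponding elementary matrix. That block vanishes in $\tilde u_r^{-1}W_{r-1}U_r$, so
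\[W_r=s_r^{-1}\tilde u_r^{-1}W_{r-1}U_rs_r\]
is again unipotent. By induction $M_r=\tilde u_1s_1\cdots\tilde u_rs_rW_r$, the reduction of $W_r$ is $1$, and the reduction of $\tilde\rho(c_r)$ is $\rho(c_r)$.

By \eqref{eq:conjugate}, the matrices associated with $\tilde\rho$ in Lemma \ref{lem:matrix} are
\[\tilde d_r=W_rQ_rD_rQ_r^{-1}W_r^{-1}.\]
They are strictly block upper triangular, and the $(2j-1,2j)$ block of $\tilde d_n$ is $(-t_j\epsilon y_j)y_j^{-1}=-t_j\epsilon$. So $\tilde\rho$ is a representation over $\OO$ which lifts $\rho$. This proves Theorem \ref{thm:lift}.\qed

\section{Lagrangian Floer Homology}\label{sec:floer}

A Lagrangian sphere has no deformations. The lift provided by Theorem \ref{thm:lift} must therefore agree with its integral Floer complex, and this excludes torsion.

\begin{lem}\label{lem:sphere}
If $L\subset X_\Lambda$ is a Lagrangian sphere, then $HF(\Delta_K,L;\Z)$ is free for every cocore $\Delta_K$.
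\end{lem}

\begin{proof}
Let $M$ be the module of Theorem \ref{thm:surgery}, and fix a prime $p$. As recalled in \S\ref{sec:surgery}, $M\otimes\kk$ is quasi-isomorphic to a representation on its homology. By Theorem \ref{thm:lift}, this representation lifts to a representation $V$ over $\OO$. We regard $V$ as a differential graded module with zero differential.

Let $E$ be the finite free complex over $\OO$ which computes $\Ext(M\otimes\OO,V)$. By Theorem \ref{thm:surgery}, the homology of $E\otimes\kk$ is $H^*(S^2;\kk)$, which lies in even degree. Over a local ring, a finite free complex is the direct sum of a contractible complex and a complex whose differential reduces to zero. For $E$ the second summand lies in even degree, so its differential vanishes. Hence every homology class of $E\otimes\kk$ lifts to $E$.

Lift the class of a quasi-isomorphism. This gives a chain map $M\otimes\OO\to V$ whose cone is acyclic after reduction. By the same splitting, the cone is contractible. Since $\OO$ is flat over $\Z$, we conclude that $H(M)\otimes\OO\cong V$ is a free $\OO$-module. Thus $H(M)$ has no $p$-torsion, and $p$ was arbitrary.
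\end{proof}

\begin{thmPlanar}
Let $L_0,L_1$ be connected oriented exact Lagrangian surfaces of genus zero in a four-dimensional Weinstein domain, with nonempty and disjoint Legendrian boundaries. Give each the spin structure which bounds on every boundary circle. Then $HF(L_0,L_1;\Z)$ is a free abelian group.
\end{thmPlanar}

\begin{proof}
Attach a Weinstein handle along each component of $\partial L_0$ and $\partial L_1$. The cores complete $L_0$ and $L_1$ to Lagrangian spheres $\widehat L_0$ and $\widehat L_1$, over which the spin structures extend. Attach also, disjointly from these, one $2$-handle cancelling each $1$-handle of the original domain. After the cancellations, the enlarged domain has the form $X_\Lambda$, and the handles attached along $\partial L_0$ are among the handles attached along $\Lambda$.

The spheres have no new intersection points, and the Liouville form vanishes on their parts outside the original domain. By the maximum principle of \cite[Lemma 7.2]{AS}, no strip leaves that domain. So
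\[HF(L_0,L_1;\Z)\cong HF(\widehat L_0,\widehat L_1;\Z).\]
Let $\Delta$ be the cocore of one of the handles attached along $\partial L_0$. It meets $\widehat L_0$ transversely in one point and misses $\widehat L_1$. Applying $HF(\Delta,-)$ to the cone in Theorem \ref{thm:twist} gives, for every field $F$,
\[\dim HF(\widehat L_0,\widehat L_1;F)=\dim HF(\Delta,\tau_{\widehat L_0}\widehat L_1;F).\]
The right side is independent of $F$, by Lemma \ref{lem:sphere} applied to the sphere $\tau_{\widehat L_0}\widehat L_1$. The universal coefficient theorem now shows that $HF(L_0,L_1;\Z)$ has no torsion.
\end{proof}

\section{Heegaard Floer Homology}\label{sec:heegaard}

We use the notation of \S\ref{sec:hf} and write $X=\Sym^2\Sigma$. Theorem \ref{thm:main} will follow from:

\begin{thm}\label{thm:diagram}
If $\alpha_1,\alpha_2,\beta_1,\beta_2$ are linearly independent in $H_1(\Sigma;\Q)$, then the homology of $CF(\T_\alpha,\T_\beta)$ is a free abelian group.
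\end{thm}

We will replace the tori by annuli, to which Theorem \ref{thm:planar} applies.

\subsection{The symplectic form}
Fix a complex structure on the closed surface, and cylindrical coordinates $(s,\theta)$ near each puncture of $\Sigma$, with $s\to\infty$ at the puncture. Since $\alpha_1$ and $\alpha_2$ are independent, each component of their complement contains a puncture. So there are two rays which leave a point of $\alpha_2$ on opposite sides and run to punctures, and which are otherwise disjoint from each other and from $\alpha_1\cup\alpha_2$. Choose two such rays for $\beta_2$ as well. We put the curves and rays of the two families in general position, and arrange that near the punctures the four rays are distinct lines $\theta=\text{const}$.

Choose an exhausting strictly subharmonic function $\varphi$ on $\Sigma$, equal to a quadratic function of $s$ near each puncture, such that $d^c\varphi$ has integral zero on $\alpha_1$ and on $\beta_1$. To construct it, start from any strictly subharmonic function. The curves are independent, and every class in $H^1(\Sigma;\mathbb C)$ has a holomorphic representative, so we can correct the two integrals by adding a harmonic function. Then cut off far out on the ends and add a sufficiently convex function of $s$ there.

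The function $\varphi(x)+\varphi(y)$ on $X$ is smooth away from the diagonal. As in \cite{Pe} (see also \cite{Au}), smooth it in a thin neighborhood of the diagonal to an exhausting strictly plurisubharmonic function $\Phi$. We take the correction to be invariant under translation on the cylindrical ends, so that the K\"ahler metric has bounded geometry. Put $\lambda=-d^c\Phi$. All products of disjoint curves used below lie outside the chosen neighborhood, so they are Lagrangian for $d\lambda$. By bounded geometry, a bound on the area of a holomorphic strip between them gives a bound on its diameter.

\subsection{Tori to annuli}
Let $\widetilde X$ be the universal cover of $X$. Choose closed $1$-forms $\eta_1,\dots,\eta_4$ on $\Sigma$, dual to $\alpha_1,\alpha_2,\beta_1,\beta_2$ and equal to multiples of $d\theta$ near the punctures. The sums $\int^x\eta_i+\int^y\eta_i$ define a map $F:\widetilde X\to\R^4$. Parametrize the four curves by $s_1,\dots,s_4\in\R/\Z$. On lifts $\widetilde\T_\alpha$ and $\widetilde\T_\beta$ of the tori we have, respectively,
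\begin{equation}\label{eq:linear}
F=(s_1,s_2,0,0)+O(1),\qquad F=(0,0,s_3,s_4)+O(1).
\end{equation}
So the lifts are planes with finitely many intersection points, and no nontrivial deck transformation preserves both. The complex $CF(\T_\alpha,\T_\beta)$ is the direct sum of the complexes $CF(\widetilde\T_\alpha,\widetilde\T_\beta)$, taken over pairs of lifts up to deck transformations. Since a plane has only one spin structure, these summands do not depend, up to isomorphism, on the spin structures of the tori.

\begin{lem}\label{lem:wind}
Fix lifts $\widetilde\T_\alpha$ and $\widetilde\T_\beta$. There are properly embedded arcs $a,b\subset\Sigma$, disjoint from $\alpha_1$ and $\beta_1$ respectively and ending along the chosen rays, such that $CF(\widetilde\T_\alpha,\widetilde\T_\beta)$ is a direct summand of $CF(\alpha_1\times a,\beta_1\times b)$.
\end{lem}

\begin{proof}
Let $a_\ell$ be the immersed arc which comes in along one ray, runs $2\ell$ times around $\alpha_2$, and leaves along the other ray, with the two junctions rounded. Define $b_\ell$ in the same way from $\beta_2$. The immersed annulus $\alpha_1\times a_\ell$ has a lift $\widetilde A_\ell\subset\widetilde X$, an embedded plane, which agrees with $\widetilde\T_\alpha$ for $|s_2|\leq\ell-1$. On the rest of $\widetilde A_\ell$ we have
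\[F=(s_1,\pm\ell,0,0)+O(1),\]
uniformly in $\ell$. There is a similar lift $\widetilde B_\ell$ of $\beta_1\times b_\ell$. Together with \eqref{eq:linear}, this shows that for large $\ell$,
\[\widetilde A_\ell\cap\widetilde B_\ell=\widetilde\T_\alpha\cap\widetilde\T_\beta.\]

All four planes are exact, and we may choose primitives of $\lambda$ which agree on their common parts. Hence the area of a strip between two given intersection points does not depend on $\ell$. The geometry of $\widetilde A_\ell$ and $\widetilde B_\ell$ is bounded uniformly in $\ell$, since they are built from translates of finitely many pieces. So all strips, both for these planes and for the lifted tori, lie in a compact subset of $\widetilde X$ which does not depend on $\ell$. For large $\ell$ the two pairs of planes agree on a neighborhood of that subset, and therefore
\[CF(\widetilde A_\ell,\widetilde B_\ell)=CF(\widetilde\T_\alpha,\widetilde\T_\beta).\]

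Fix such an $\ell$. The two rays lie on opposite sides of $\alpha_2$, so separating the turns of $a_\ell$ into a spiral gives an embedded arc $a$, as close to $a_\ell$ as we like. Obtain $b$ from $b_\ell$ likewise. For a small enough perturbation, the intersection points of our two lifts and the rigid strips between them persist, with their signs, and no others appear. The Floer complex of $\alpha_1\times a$ and $\beta_1\times b$ is a direct sum over pairs of lifts, and our pair gives the required summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagram}]
By Lemma \ref{lem:wind}, it suffices to show that $HF(A,B;\Z)$ is free for the annuli $A=\alpha_1\times a$ and $B=\beta_1\times b$. They are exact by our choice of $\varphi$. For a large regular value $c$, the set $X_c=\{\Phi\leq c\}$ is a Stein domain, and hence a Weinstein domain \cite{CE}. It meets $A$ and $B$ in compact annuli with disjoint boundaries. We must make these boundaries Legendrian.

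An end of $A$ is the product of $\alpha_1$ and a ray. There $\lambda$ restricts to $df$, for a function $f$ on $\alpha_1$. Extend $f$ to a compactly supported function on $\Sigma$. Choose a function $\chi(\theta)$ on the cylindrical end containing the ray, equal to $1$ near this ray and to $0$ near the other rays. For large $c$, the formula $f(x)\chi(\theta(y))$ defines a function near $\partial X_c$, supported away from the diagonal. Let $G$ be the sum of these functions for the four ends of $A$ and $B$, extended arbitrarily over $X_c$. Then $\lambda-dG$ vanishes on $A$ and $B$ near $\partial X_c$.

Along $\partial X_c$ the norm of $dG$ is bounded independently of $c$, while on its support the norm of $d\Phi$ tends to infinity with $c$. So for large $c$ the Liouville vector fields of the forms $\lambda-\tau\,dG$, $0\leq\tau\leq1$, all point outward. This is a Liouville homotopy, at the end of which $A$ and $B$ are exact with Legendrian boundary. The strips between $A$ and $B$ have area, and hence diameter, bounded independently of $c$. Thus making the almost complex structure of contact type near $\partial X_c$ does not change the Floer complex. Theorem \ref{thm:planar} now applies.
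\end{proof}

\subsection{Three-manifolds and knots}
We finish by proving the main theorem.

\begin{thmMain}
Let $Y$ be a rational homology $3$-sphere.
\begin{enumerate}
\item If $Y$ has Heegaard genus at most two, then $\widehat{HF}(Y;\Z)$ is a free abelian group.
\item If $K\subset Y$ is a $(g,b)$-knot with $g+b\leq3$, then $\widehat{HFK}(Y,K;\Z)$ is a free abelian group.
\end{enumerate}
\end{thmMain}

\begin{proof}
After stabilizing if necessary, we have a diagram as in \S\ref{sec:hf}. Attaching disks to $\Sigma$ along the four curves gives a space homotopy equivalent to the complement of a point of $Y$ in case (1), and to $Y\setminus K$ in case (2). Its second rational homology is the kernel of the map $\Q^4\to H_1(\Sigma;\Q)$ given by the four curves. In both cases this homology vanishes, because $Y$ is a rational homology sphere. So the curves are independent, and by Theorem \ref{thm:diagram} the homology of the diagram is free. This homology is $\widehat{HF}(Y;\Z)$ in case (1), and a direct sum of copies of $\widehat{HFK}(Y,K;\Z)$ in case (2).
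\end{proof}

\end{document}
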